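\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{conj}[theorem]{Conjecture}
\def\tr{{\rm Tr}\,}
\def\proof{\noindent{\bf Proof: }}
\def\qed{~~{\bf QED}\medskip}
\def\cA{{\cal A}}
\def\cW{{\cal W}}
\def\re{{\rm Re}\,}
\def\im{{\rm Im}\,}

\title{Block Factorization of Relative Entropy and Local Effective
Hamiltonians for Non-Commuting Gibbs States}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove Shearer's inequality, or block factorization of the relative
entropy, for high temperature Gibbs states of arbitrary finite range quantum
Hamiltonians on graphs of bounded degree. It holds for all weights on all
subsets, with constant $1-O(\beta)$ independent of the size of the system,
and the order in $\beta$ is optimal. The proof uses resolvents of the relative
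modular operator to write the conditional relative entropy as the squared norm
of an expression linear in the state. This gives a form of strong
subadditivity with a multiplicative error. We also prove that every marginal
of such a Gibbs state has an effective Hamiltonian whose terms decay
exponentially with their diameter. No commutativity is assumed in either
result.
\end{abstract}

\tableofcontents

\section{Introduction}

A classical spin system on a finite set $\Lambda$ is described by a probability
distribution $\sigma$ on configurations. Let $\rho$ be a second distribution
and let $\rho_S,\sigma_S$ be the marginals on $S\subset\Lambda$. The part of
the relative entropy which is lost by ignoring a block $A$ is the conditional
relative entropy
\begin{equation}
D_A=D(\rho\|\sigma)-D(\rho_{A^c}\|\sigma_{A^c}).
\end{equation}
Give each block a weight $\alpha_A\ge0$ and put
\[
\gamma(\alpha)=\min_{j\in\Lambda}\sum_{A\ni j}\alpha_A,\qquad
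\Gamma(\alpha)=\max_{j\in\Lambda}\sum_{A\ni j}\alpha_A .
\]
When $\sigma$ is a product, Shearer's inequality \cite{CGFS} says that
\begin{equation}\label{shearer}
\sum_A\alpha_AD_A\ \ge\ \gamma(\alpha)\,D(\rho\|\sigma).
\end{equation}
Caputo and Parisi \cite{CP} showed that this survives interactions.
\begin{theorem}
If $\sigma$ is the Gibbs measure of a classical nearest neighbor system in a
box of ${\bf Z}^\nu$ with strong spatial mixing, then (\ref{shearer}) holds
up to a constant factor independent of the box and of the weights.
\end{theorem}
This property is called block factorization. It was extended to graphs of
bounded degree in \cite{BCC}. It bounds the mixing time of every block dynamics
at once, including those which update a fixed fraction of the system in each
step.

For quantum systems $\rho$ and $\sigma$ are density matrices and
$D(\rho\|\sigma)=\tr\rho(\log\rho-\log\sigma)$. For product states,
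(\ref{shearer}) follows from strong subadditivity \cite{LiebR}; see
\cite{BSW}. The extension to correlated states was begun by Capel, Lucia and
P\'erez-Garc\'ia \cite{CLP1,CLP2}, who treated two blocks. Their error factor
is small for Gibbs states only when the two retained regions are far apart in
relation to their size. Later factorizations concern commuting Hamiltonians or
carry additive errors; see \cite{CGKR} and the survey \cite{LC}.

For non-commuting Hamiltonians there has recently been decisive progress on
single site dynamics. Capel, P\'erez-Garc\'ia and Scandi \cite{CPS} proved a
modified logarithmic Sobolev inequality on chains with a logarithmic loss.
Size-independent constants were obtained by Gao, Guo and Wang \cite{GGW} on
chains, and by Chen, Ding and Lu \cite{CDL} for classes which include high
temperature in every dimension. Single site inequalities do not give block
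factorization. A parity constraint already shows that $D_A$ can be smaller
than $\sum_{j\in A}D_j$ by a factor $|A|$. The classical passage to general
blocks uses the Markov property, which non-commuting Gibbs states lack.

In this paper we prove block factorization for every finite range quantum
Hamiltonian at sufficiently small inverse temperature $\beta$.
Theorem \ref{thm:main} gives
\begin{align}
\sum_A\alpha_AD_A&\ge(1-C\beta)\,\gamma(\alpha)\,D(\rho\|\sigma),
\label{main1}\\
\sum_S\alpha_SD(\rho_S\|\sigma_S)&\le(1+C\beta)\,\Gamma(\alpha)\,
D(\rho\|\sigma),\label{main2}
\end{align}
where $C$ does not depend on $\Lambda$, $\rho$ or $\alpha$.

The proof requires control of $\log\sigma_S$ for arbitrary $S$, which is a
known problem in its own right. Kuwahara, Kato and Brand\~ao \cite{KKB}
announced that $\log\sigma_S$ is a sum of quasi-local terms at high
temperature, but their cluster expansion was later found to have a gap. Bluhm,
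Capel and P\'erez-Hern\'andez \cite{BCP} discuss the gap and obtain
quasi-locality under a commutativity hypothesis. The general estimates of
Kuwahara \cite{Ku} deteriorate with the size of the region traced out.
Theorem \ref{thm:eff} gives exponential decay in the diameter, uniformly in
$S$ and with no such hypothesis. We know of no earlier proof of either theorem.

Our starting point is the method of Lesniewski and Ruskai \cite{LR}. They wrote
the relative entropy as an integral of resolvents of the relative modular
operator, and proved that each resolvent form contracts by completing a square.
We complete the square about a trial operator built from $\sigma$ alone.
Erasing a site $k$ can then increase $D_j$ only through the change in this
trial operator, which is exponentially small in the distance from $j$ to $k$.
The same resolvents have been used for the stability of data processing
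\cite{CV} and for entropy decay \cite{GG,GGW}. Other exact formulas for the
loss of relative entropy were found by Yang \cite{Y1}.

Section 2 contains the definitions and the integral representations. Section 3
treats the modular operators of marginals and their effective Hamiltonians.
Section 4 proves an inequality for two sites, from which Section 5 derives block
factorization and some applications.

\section{Conditional Relative Entropy and Resolvents}

\subsection{Definitions}

\begin{definition}
A spin system with parameters $(d,g,R)$ consists of a finite connected graph
$\Lambda$ of degree at most $g$, a Hilbert space of dimension at most $d$ at
each site, and a Hamiltonian $H=\sum_Xh_X$. The sum is over non-empty sets of
diameter at most $R$, each $h_X$ is a self-adjoint element of the algebra
$\cA_X$ of operators supported in $X$, and $\sum_{X\ni l}\|h_X\|\le1$ for
every site $l$. The Gibbs state is $\sigma=e^{-\beta H}/\tr e^{-\beta H}$.
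\end{definition}

We write $|j-l|$ for the graph distance, $\|\cdot\|_p$ for the Schatten norms,
$\|\cdot\|=\|\cdot\|_\infty$, and $\langle X,Y\rangle=\tr X^*Y$. Let $E_U$ be
the trace-preserving conditional expectation onto $\cA_{U^c}$, i.e., the
partial trace over $U$ tensored with the maximally mixed state. We abbreviate
$E_Ux$ by $x^U$, and $U\cup\{j\}$ by $U+j$. Thus
\[
D_U=D(\rho\|\sigma)-D(\rho^U\|\sigma^U),\qquad D_\Lambda=D(\rho\|\sigma).
\]
Let $\cW_l$ be the set of Weyl (generalized Pauli) unitaries at $l$. Then
$E_lx$ is the average of $w^*xw$ over $w\in\cW_l$, so $P\le d^2P^l$ for
$P\ge0$. By continuity, it suffices to consider invertible $\rho$.

The letter $C$ denotes constants depending only on $d,g,R$ and on the
parameters $\mu,\lambda$ introduced below. Statements about the Gibbs state
hold for $0\le\beta\le\beta_0$, where $\beta_0>0$ depends on the same
quantities. A statement containing a decay rate $\mu$ is asserted for
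{\em every} $\mu>0$. We may therefore lose a fixed amount or fraction of $\mu$
in a proof, and we may assume $\mu\ge\log2g$, so that
$\sum_le^{-\mu|j-l|}\le2$.

\subsection{Integral representations}

Let $P,Q$ be positive definite, and let $L_P,R_Q$ denote left and right
multiplication. For $s>0$ put
\begin{equation}\label{Ms}
M_s(X;P,Q)=\langle X,(L_P+sR_Q)^{-1}X\rangle
=\sup_{Z\ne0}\frac{|\langle Z,X\rangle|^2}
{\|P^{1/2}Z\|_2^2+s\|ZQ^{1/2}\|_2^2}.
\end{equation}
Clearly
\begin{equation}\label{crude}
M_s(X;P,Q)\le\min\big\{\|P^{-1/2}X\|_2^2,\ s^{-1}\|XQ^{-1/2}\|_2^2\big\}.
\end{equation}
The supremum defining $M_s(X^U;P^U,Q^U)$ is attained in $\cA_{U^c}$, where the
quotient agrees with that in (\ref{Ms}). This gives the case of the
Lesniewski--Ruskai inequality which we need,
\begin{equation}\label{mono}
M_s(X^U;P^U,Q^U)\le M_s(X;P,Q).
\end{equation}
For a family $X=(X_s)_{s>0}$ we use the Hilbert norm
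\[
\|X\|_{P,Q}^2=\int_0^\infty M_s(X_s;P,Q)\,\frac{ds}{s}.
\]
Finally, let $B_s(P,Q)=(L_P+sR_Q)^{-1}P$, the solution of $PB+sBQ=P$. It is
$1+O(s)$ as $s\to0$ and $O(1/s)$ as $s\to\infty$. The scalar identity
$\log(x/y)=\int_0^\infty[\frac{x}{x+sy}-\frac1{1+s}]\frac{ds}{s}$ gives
\begin{equation}\label{rep}
\tr P(\log P-\log Q)=\int_0^\infty
\Big[M_s(P;P,Q)-\frac{\tr P}{1+s}\Big]\frac{ds}{s}.
\end{equation}

\begin{theorem}\label{thm:rep}
Let $\rho,\sigma$ be any invertible states, and put
$B^{(V)}_s=B_s(\rho^V,\sigma^V)$.
\begin{itemize}
\item[a)] If $V\subset V'$ and $W=B^{(V)}-B^{(V')}$, then
\[
D_{V'}-D_V=\int_0^\infty\|\rho^{1/2}W_s\|_2^2\,\frac{ds}{s}
+\int_0^\infty\|W_s\sigma^{1/2}\|_2^2\,ds .
\]
\item[b)] If $c_s=B_s(\sigma,\sigma^V)$ and $Y_s=\rho(1-c_s)-sc_s\rho^V$, then
\[
D_V=\|Y\|_{\rho,\rho^V}^2 .
\]
\end{itemize}
\end{theorem}
\proof (a) In the inner product $\langle Z,(L_\rho+sR_\sigma)Z'\rangle$, the
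operator $B_s^{(V)}$ is the orthogonal projection of $B_s(\rho,\sigma)$ onto
$\cA_{V^c}$. Its squared norm is $M_s(\rho^V;\rho^V,\sigma^V)$. Apply
Pythagoras' theorem and (\ref{rep}).

(b) Since $Y_s=\rho-(L_\rho+sR_{\rho^V})c_s$, expanding the square gives
\[
M_s(Y_s;\rho,\rho^V)=M_s(\rho;\rho,\rho^V)
-\big[2\re\tr\rho c_s-\tr\rho c_sc_s^*-s\tr\rho^Vc_s^*c_s\big].
\]
By (\ref{rep}), $\|Y\|^2_{\rho,\rho^V}=\tr\rho(\log\rho-\log\rho^V)-\ell(\rho)$
for all positive definite $\rho$, where $\ell$ is linear. The left side is
non-negative and vanishes at $\rho=\sigma$. Hence $\ell$ is the derivative of
the first term on the right at $\sigma$, namely
$\ell(\rho)=\tr\rho(\log\sigma-\log\sigma^V)$. The right side is then $D_V$.
\qed

The next lemma uses a rescaling of $s$ which also appears in the first example
of \cite{LR}.

\begin{lemma}\label{lem:scale}
Let $b_s=B_s(P,Q)$. Then
\begin{equation}\label{purif}
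\int_0^\infty b_sQb_s^*\,ds=P,
\end{equation}
and for every operator $X$ and positive definite $P'$,
\begin{equation}\label{scale}
\|X(1-b)\|_{P',Q}^2=\int_0^\infty M_s(X;P',P)\frac{s\,ds}{(1+s)^2}
\le\|XP^{-1/2}\|_2^2 .
\end{equation}
\end{lemma}
\proof If $Qe=qe$, then $b_se=P(P+sq)^{-1}e$. Expand both left sides in an
eigenbasis of $Q$ and substitute $u=sq$ in each term. The first becomes
$\int_0^\infty P^2(P+u)^{-2}du=P$. The second becomes
\[
\int_0^\infty u\,\tr X^*(P'+u)^{-1}X(P+u)^{-2}\,du .
\]
Now diagonalize $P'$ on the left and $P$ on the right, and substitute $u=sy$,
where $y$ is the eigenvalue of $P$. This gives the equality in (\ref{scale}).
The inequality follows from (\ref{crude}). \qed

\section{Modular Operators of Marginals}

From now on $\sigma$ is the Gibbs state. Fix $U\subset\Lambda$, and write
$\vartheta=\sigma^U$ and $\Delta^zx=\vartheta^zx\vartheta^{-z}$.

\subsection{Integer powers}

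A {\em string} is a tensor product of Weyl operators. Let $|w|$ be the size of
its support and $r_l(w)$ the largest distance from $l$ to a point of the
support, with $r_l(1)=0$. For $x=\sum_wx_ww$ and $\lambda\ge1$ define
\[
\|x\|_{l,\lambda}=\sum_w|x_w|\,\lambda^{|w|}e^{\mu r_l(w)} .
\]
This norm is submultiplicative and dominates $\|x\|$. It is invariant under
adjoints and is contracted by every $E_V$. If $l'$ is in the support of $w$,
the triangle inequality for distances gives
\begin{equation}\label{attach}
\|wy\|_{l,\lambda}=\|yw\|_{l,\lambda}\le\|w\|_{l,\lambda}\|y\|_{l',\lambda}.
\end{equation}
The recursion in the following proof is of the Kirkwood--Salsburg type used to
prove uniqueness of KMS states \cite[Section 6.2]{BR}.

\begin{lemma}\label{lem:int}
If $l\notin U$, $w\in\cW_l$, and $n$ is an integer with $|n|\le3$, then
$\|\Delta^nw-w\|_{l,\lambda}\le C\beta$.
\end{lemma}
\proof By (\ref{attach}), any string $w'$ satisfies
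$\|[H,w']\|_{l,\lambda}\le C|w'|\,\|w'\|_{l,\lambda}$. The strings in $[H,w']$
have size at most $|w'|+C$. Hence the $m$-fold commutator of $H$ with $w$ has
norm at most $\lambda C^mm!$. Summing the exponential series gives
\begin{equation}\label{full}
\|\sigma w\sigma^{-1}-w\|_{l,\lambda}\le C\beta
\qquad(l\in\Lambda,\ w\in\cW_l).
\end{equation}
Since $\sigma^l\sigma^{-1}$ is the average of $w^*\sigma w\sigma^{-1}$ over
$\cW_l$, its inverse $K_l=\sigma(\sigma^l)^{-1}$ satisfies
$\|K_l-1\|_{l,\lambda}\le1/2$ for small $\beta$.

We claim that $\Pi x=E_U(x\sigma)\vartheta^{-1}$ is a contraction for
$\|\cdot\|_{l,\lambda}$. Its norm $c$ is finite and is attained on a string. If
the support of a string $w'$ misses $U$, then $\Pi w'=w'$. Otherwise choose
$l'\in U$ in the support, and let $y=E_{l'}(w'(K_{l'}-1))$. As $E_{l'}w'=0$,
\[
E_{l'}(w'\sigma)=E_{l'}(w'K_{l'})\,\sigma^{l'}=E_{l'}(y\sigma).
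\]
Thus $\Pi w'=\Pi y$, while $\|y\|_{l,\lambda}\le\frac12\|w'\|_{l,\lambda}$ by
(\ref{attach}). So $c\le\max(1,c/2)$, which proves the claim.

For $l\notin U$ we have $\vartheta w=E_U(\sigma w)$, and therefore
$\Delta w-w=\Pi(\sigma w\sigma^{-1}-w)$. With (\ref{full}) this proves the case
$n=1$. The case $n=-1$ follows by taking adjoints.

Applying the automorphisms $\Delta^{\pm1}$ to the single site factors of a
string now gives $\|\Delta^{\pm1}x\|_{l,\lambda}\le\|x\|_{l,2\lambda}$ for
$x\in\cA_{U^c}$. Write $\Delta^nw-w$ as a telescoping sum and use the case
$n=\pm1$ with $4\lambda$ in place of $\lambda$. \qed

\subsection{Complex powers}

We pass from integer to complex powers without expanding $\log\vartheta$. The
result is a bound of Lieb--Robinson type \cite{LiebRob}. As in quantum belief
propagation \cite{Ha}, a function of $\Delta$ is written as an integral over
real times with an exponentially decaying kernel.

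\begin{theorem}\label{thm:LR}
Let $B$ be any operator and $p\in\{2,\infty\}$. Put
$\kappa(x)=\|[x,B]\vartheta^{1/p}\|_p$ and
$\kappa_l=\max_{w\in\cW_l}\kappa(w)$. For $l\notin U$, $w\in\cW_l$ and
$|\re z|\le3$,
\begin{align}
\|\Delta^zw-w\|&\le C\beta e^{|\im z|},\label{LR1}\\
\kappa(\Delta^zw-w)&\le C\beta e^{|\im z|}
\sum_{l'\notin U}e^{-\mu|l-l'|}\kappa_{l'} .\label{LR2}
\end{align}
\end{theorem}
\proof The function $\psi(t)=\frac\pi8\cosh^{-2}(\pi t/2)$ decays like
$e^{-\pi|t|}$, and
$\int_{\bf R}\psi(t)e^{it\xi}dt=\xi/(2\sinh\xi)$. By the spectral theorem,
\begin{equation}\label{gen}
\frac{d}{dt}\Delta^{it}w=i\int_{\bf R}\psi(t')\,
\Delta^{i(t+t')}(\Delta w-\Delta^{-1}w)\,dt' .
\end{equation}
Together with Lemma \ref{lem:int}, this gives
$\|\Delta^{it}w-w\|\le C\beta|t|$, and then (\ref{LR1}) on the lines
$\re z=\pm3$. For a point $z_0$ inside the strip, apply the maximum principle
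to $e^{(z-z_0)^2}(\Delta^zw-w)$. This proves (\ref{LR1}). In particular
$\|\Delta^{\pm1/2}w\|\le2$ for small $\beta$.

The Leibniz rule gives
$\kappa(xy)\le\|x\|\kappa(y)+\kappa(x)\|\Delta^{-1/p}y\|$. For a string $w'$ in
$\cA_{U^c}$, $\kappa(w')$ is therefore at most $2^{|w'|}$ times the sum of
$\kappa_{l'}$ over its support. Let $T$ be the matrix $(e^{-\mu|l-l'|})$
indexed by $U^c$. Then
\begin{equation}\label{lip}
\kappa(x)\le\|x\|_{l,2}\sum_{l'}T_{ll'}\kappa_{l'}\qquad(x\in\cA_{U^c}).
\end{equation}
Replacing $B$ by $\Delta^{-it}B$ turns $\kappa(x)$ into
$\kappa(\Delta^{it}x)$. Define the finite numbers
\[
\varphi_l=\sup_{t\in{\bf R}}\ \max_{w\in\cW_l}e^{-|t|}\kappa(\Delta^{it}w).
\]
Then (\ref{lip}) for $\Delta^{-it}B$ and Lemma \ref{lem:int} give
\begin{equation}\label{step}
\kappa\big(\Delta^{it}(\Delta^nw-w)\big)\le C\beta e^{|t|}(T\varphi)_l
\qquad(|n|\le3).
\end{equation}
Insert this in (\ref{gen}) and integrate over $t$ to obtain
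\begin{equation}\label{real}
\kappa(\Delta^{it}w-w)\le C\beta e^{|t|}(T\varphi)_l .
\end{equation}
Hence $\varphi_l\le\kappa_l+C\beta(T\varphi)_l$.

Let $T'$ be the matrix $T$ with $\mu$ replaced by $\mu-\log2g$. Then $T\le T'$
and $T'T\le2T'$ entrywise. Multiply the last inequality by $T'$ and absorb the
last term. For small $\beta$ this gives
\[
(T\varphi)_l\le(T'\varphi)_l\le2\sum_{l'}T'_{ll'}\kappa_{l'} .
\]
Now (\ref{step}) and (\ref{real}) give (\ref{LR2}) on $\re z=\pm3$, and the
maximum principle applies as before. \qed

To compare different marginals we use the relative modular cocycles
\[
\zeta_j^U(z)=(\sigma^U)^z(\sigma^{U+j})^{-z}\qquad(j\notin U).
\]

\begin{theorem}\label{thm:cocycle}
Let $|\re z|\le3$ and $\epsilon(z)=C\beta e^{|\im z|}$.
\begin{itemize}
\item[a)] $\|\zeta_j^U(z)-1\|\le\epsilon(z)$.
\item[b)] With $\kappa$ as in Theorem \ref{thm:LR}, both
$\kappa(\zeta_j^U(z))$ and $\kappa(\zeta_j^U(z)^*)$ are at most
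$\epsilon(z)\sum_{l\notin U}e^{-\mu|j-l|}\kappa_l$.
\item[c)] If $k\notin U+j$, then
$\|\zeta_j^U(z)-\zeta_j^{U+k}(z)\|\le\epsilon(z)e^{-\mu|j-k|}$.
\end{itemize}
\end{theorem}
\proof We realize the $2\times2$ matrix trick of Connes as a marginal of a larger
spin system. Attach two new leaves to $j$: a copy $j'$ of the site and a qubit
$\bar j$, called its flag. Do the same for $k$. (For (a) and (b), $k$ may be
omitted.) Conjugate $H$ by the unitary which swaps $j$ with $j'$ when the flag
$\bar j$ is set, and $k$ with $k'$ when $\bar k$ is set. The result is a spin
system with parameters $(d,g+2,R+2)$. Erasing $U\cup\{j',k'\}$ from its Gibbs
state leaves a multiple of
\[
\hat\vartheta=\sum_{F\subset\{j,k\}}\sigma^{U\cup F}\otimes|F\rangle\langle F|,
\]
where $F$ lists the flags which are set. If $x=|0\rangle\langle1|$ at $\bar j$,
then
\[
\hat\vartheta^zx\hat\vartheta^{-z}=x\otimes\big(\zeta_j^U(z)\otimes
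|0\rangle\langle0|_{\bar k}+\zeta_j^{U+k}(z)\otimes
|1\rangle\langle1|_{\bar k}\big).
\]
By linearity, Theorem \ref{thm:LR} applies to $x$ and to $x^*$. Now (a) is
(\ref{LR1}). Part (c) is (\ref{LR2}) with $p=\infty$ and $B$ the flip of
$\bar k$.

By (a), the spectrum of $\sigma^U(\sigma^{U+j})^{-1}$ lies within $C\beta$ of
$1$. Thus, for small $\beta$,
\begin{equation}\label{comp}
\sigma^{U\cup F}\le2\,\sigma^{U\cup F'}\qquad(F,F'\subset\{j,k\}).
\end{equation}
For (b), apply (\ref{LR2}) to $B\otimes1$, which commutes with all operators at
the new sites, and use (\ref{comp}) to replace each weight $\sigma^{U\cup F}$
by $\sigma^U$. For the adjoint, use $x^*$ and $-\bar z$. \qed

\subsection{Effective Hamiltonians}

\begin{theorem}\label{thm:eff}
For every $U\subset\Lambda$ there are self-adjoint operators $\Phi_{j,r}$,
supported in $\{l\notin U:|l-j|\le r\}$, such that
\[
-\log\sigma^U={\rm const}+\beta E_UH+\sum_{j\in U}\sum_{r\ge0}\Phi_{j,r},
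\qquad\|\Phi_{j,r}\|\le C\beta e^{-\mu r}.
\]
Moreover, for pairwise disjoint $A,S,A'\subset\Lambda$,
\begin{equation}\label{mcmi}
\|\log\sigma_{ASA'}+\log\sigma_S-\log\sigma_{AS}-\log\sigma_{SA'}\|
\le C\beta\sum_{j\in A}\sum_{k\in A'}e^{-\mu|j-k|}.
\end{equation}
\end{theorem}
\proof The derivative of $\zeta_j^V$ at $0$ is
$G_j^V=\log\sigma^V-\log\sigma^{V+j}$. Cauchy's estimate and
Theorem \ref{thm:cocycle} give, for $w\in\cW_l$ and $k\notin V+j$,
\[
\|G_j^V\|\le C\beta,\quad\|[G_j^V,w]\|\le C\beta e^{-\mu|j-l|},\quad
\|G_j^V-G_j^{V+k}\|\le C\beta e^{-\mu|j-k|}.
\]
The last bound gives (\ref{mcmi}) on erasing the sites of $A$ and $A'$ one at a
time.

Erasing the sites of $U$ one at a time gives
$-\log\sigma^U=-\log\sigma+\sum_{j\in U}G_j$, where each $G_j$ is some $G_j^V$.
Apply $E_U$, which fixes the left side. With $Y_r=\{l:|l-j|>r\}$, put
$\Phi_{j,0}=E_UE_{Y_0}G_j$ and $\Phi_{j,r}=E_U(E_{Y_r}-E_{Y_{r-1}})G_j$ for
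$r\ge1$. The required bound follows from
$\|G-E_YG\|\le\sum_{l\in Y}\max_{w\in\cW_l}\|[G,w]\|$. \qed

The term $\Phi_{j,r}$ is a scalar unless the ball of radius $r$ about $j$ meets
$U^c$, so the correction to $\beta E_UH$ is concentrated near the boundary. We
claim decay in the diameter, not in the number of sites. The expectation in
$\sigma$ of the operator in (\ref{mcmi}) is the conditional mutual information.
Thus (\ref{mcmi}) is an operator norm version of the high temperature bound of
Bakshi, Liu, Moitra and Tang \cite{BLMT}, with prefactor $\min(|A|,|A'|)$ in
place of $|A||A'|$. For bounds at general temperatures see \cite{Y2}.

\section{The Two-Site Inequality}

\subsection{Increments}

Fix $\rho$ and define
\[
\delta_j(U)=D_{U+j}-D_U\ge0,\qquad m_j(U)=\max_{U'\supset U}\delta_j(U').
\]
Both vanish when $j\in U$, and $m_j(U)$ decreases as $U$ grows. When $\sigma$ is
a product, strong subadditivity says that $\delta_j(U+k)\le\delta_j(U)$. We
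prove the following substitute.

\begin{theorem}\label{thm:two}
For all $U,j,k$,
\[
\delta_j(U+k)\le\delta_j(U)+C\beta\sum_le^{-\mu(|j-k|+|j-l|)}\,m_l(U).
\]
\end{theorem}

Inequality (\ref{mcmi}) would give an additive error, independent of $\rho$.
That is not enough, since the error must later be compared with
$D(\rho\|\sigma)$, which can be arbitrarily small.

We may assume that $j,k$ are distinct and not in $U$. {\em For the rest of this
section we write $\rho,\sigma,m_l$ for $\rho^U,\sigma^U,m_l(U)$.} By
(\ref{comp}), any two of $\sigma,\sigma^j,\sigma^k,\sigma^{jk}$ are comparable
within a factor $2$. In the notation of Theorem \ref{thm:rep}, put
\[
B=B^{(\emptyset)},\qquad a=B^{(j)},\qquad b=B^{(jk)}.
\]
For a family $F=(F_t)$ and an operator $x$, let
\[
\|F\|_\sigma^2=\int_0^\infty\|F_t\sigma^{1/2}\|_2^2\,dt,\qquad
\|x\|_*=\max_{\theta=0,\pm1/2}\|\sigma^\theta x\sigma^{-\theta}\| .
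\]
Both $\|xF\|_\sigma$ and $\|Fx\|_\sigma$ are at most $\|x\|_*\|F\|_\sigma$. By
Theorem \ref{thm:rep}(a),
\begin{equation}\label{incr}
\|B^{(V)}-B^{(V')}\|_\sigma^2\le\sum_{l\in V'\setminus V}m_l
\qquad(V\subset V').
\end{equation}
All errors will be measured by the seminorm
\[
N(x)=\|[x,B]\|_\sigma+\|[x^*,B]\|_\sigma+\|x\|_*\sqrt{m_j+m_k}.
\]
It satisfies $N(x^*)=N(x)$, and (\ref{incr}) gives
\begin{equation}\label{swap}
\|xF-F'x\|_\sigma\le2N(x)\qquad(F,F'\in\{B,a,b\}).
\end{equation}

\begin{lemma}\label{lem:f}
Let $f(z)=\zeta_j^U(z)-\zeta_j^{U+k}(z)$. For $|\re z|\le2$,
\[
N(f(z))\le C\beta e^{|\im z|}\,\Theta,\qquad
\Theta=\sum_le^{-\mu(|j-k|+|j-l|)}\sqrt{m_l}.
\]
\end{lemma}
\proof For $\zeta=\zeta_j^U$ we have
$\sigma^{\pm1}\zeta(z)\sigma^{\mp1}=\zeta(z\pm1)\zeta(\pm1)^{-1}$. The same
identity holds for $\zeta_j^{U+k}$ with $\sigma^k$ in place of $\sigma$, and
$\sigma^{\pm1}=\zeta_k^U(\pm1)(\sigma^k)^{\pm1}$. Hence
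Theorem \ref{thm:cocycle}(a) gives
$\|\sigma^{\pm1}f(z)\sigma^{\mp1}\|\le C\beta e^{|\im z|}$. Apply the three
lines theorem to $\theta\mapsto\sigma^\theta f(z)\sigma^{-\theta}$, using
Theorem \ref{thm:cocycle}(c) at $\re\theta=0$. This gives
\[
\|f(z)\|_*\le C\beta e^{|\im z|}e^{-\mu|j-k|/2}.
\]
Let $V=\{l:|j-l|\le|j-k|\}$. By (\ref{incr}),
\[
\|[f(z),B-B^{(V)}]\|_\sigma\le2\|f(z)\|_*\sum_{l\in V}\sqrt{m_l}.
\]
A Weyl operator $w\in\cW_l$ commutes with $B^{(V)}$ if $l\in V\cup U$.
Otherwise $[w,B^{(V)}]=[w,B^{(V)}-B^{(V+l)}]$ and $\|w\|_*\le2$, so
$\|[w,B^{(V)}]\|_\sigma\le4\sqrt{m_l}$. Apply Theorem \ref{thm:cocycle}(b) with
$p=2$ to both terms of $f$ and to each $B_t^{(V)}$. Minkowski's inequality in
$t$ then gives
\[
\|[f(z),B^{(V)}]\|_\sigma\le C\beta e^{|\im z|}
\sum_{l\notin V}e^{-\mu|j-l|}\sqrt{m_l}.
\]
The same bounds hold for $f(z)^*$. Since $j,k\in V$, they prove the lemma with
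$\mu/4$ in place of $\mu$. \qed

\subsection{Two resolvent estimates}

The next two lemmas show that a linear relation satisfied by $\sigma$ is nearly
satisfied by $\rho$.

\begin{lemma}\label{lem:A}
If $E_k(\sigma y+x\sigma^j)=0$, then for all $s>0$
\[
M_s\big(E_k(\rho y+x\rho^j);\rho^k,\rho^{jk}\big)
\le C(1+s^{-1})\big(N(x)+N(y)\big)^2 .
\]
\end{lemma}
\proof By (\ref{purif}), $\rho=\int B\sigma B^*$, $\rho^j=\int a\sigma^ja^*$ and
$\rho^{jk}=\int b\sigma^{jk}b^*$, where the integrals are over $t>0$. Put
$\eta=\sigma y+x\sigma^j$. Direct expansion gives
\begin{align*}
\rho y+x\rho^j={}&\int b\eta b^*+\int B\sigma(y^*B-by^*)^*
+\int Bx\sigma^j(a-b)^*\\
&+\int(xa-Bx)\sigma^ja^*+\int(B-b)\eta b^* .
\end{align*}
Pair this with $Z\in\cA_{\{k\}^c}$. The first term contributes nothing, because
$b\in\cA_{\{k\}^c}$ and $E_k\eta=0$. For the others we use the Schwarz
inequality, (\ref{incr}), (\ref{swap}), and the bounds
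\[
\|\sigma^{-1/2}x\sigma^j\sigma^{-1/2}\|\le2\|x\|_*,\qquad
\|\sigma^{-1/2}\eta\sigma^{-1/2}\|\le\|y\|_*+2\|x\|_* .
\]
Write $N=N(x)+N(y)$. Since
$\int\|Z^*B\sigma^{1/2}\|_2^2=\|\rho^{1/2}Z\|_2^2$, the second and third terms
are at most $CN\|\rho^{1/2}Z\|_2$. Similarly, the fourth is at most
$CN\|Z(\rho^j)^{1/2}\|_2$ and the fifth is at most
$CN\|Z(\rho^{jk})^{1/2}\|_2$. As $Z\in\cA_{\{k\}^c}$, we may replace $\rho$ by
$\rho^k$ and $\rho^j$ by $\rho^{jk}$ in these norms. Now use (\ref{Ms}). \qed

This bound is not integrable against $ds/s$ at infinity. The term responsible
needs a separate argument.

\begin{lemma}\label{lem:B}
If $E_k(x\sigma^j)=0$ and $X=E_k(x\rho^j)$, then
\[
\int_1^\infty M_s(X;\rho^k,\rho^{jk})\,\frac{ds}{s}\le CN(x)^2 .
\]
\end{lemma}
\proof For $s\ge1$ we have $1/s\le4s/(1+s)^2$. By (\ref{scale}), the integral is
therefore at most $4\|X(1-b)\|_{\rho^k,\sigma^{jk}}^2$. Let $W=a-b$. The
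equation $\rho^ja_s+sa_s\sigma^j=\rho^j$ and the identity $E_k(b_sx\sigma^j)=0$
give
\[
X(1-b_s)=E_k\big[x\rho^jW_s+s(xa_s-b_sx)\sigma^j\big].
\]
By (\ref{mono}), it suffices to bound the two terms in brackets in the norm
$\|\cdot\|_{\rho,\sigma^j}$. The second has norm at most $CN(x)$ by
(\ref{crude}) and (\ref{swap}).

For the first, write $x\rho^j=X_1+X_2$ with
\[
X_1=\int Bx\sigma^ja^*,\qquad X_2=\int(xa-Bx)\sigma^ja^* .
\]
The Schwarz inequality, (\ref{purif}) and (\ref{swap}) give
\[
\|\rho^{-1/2}X_1(\rho^j)^{-1/2}\|\le C\|x\|_*,\qquad
\|X_2(\rho^j)^{-1/2}\|_2\le CN(x).
\]
Since $W_s\in\cA_{\{j\}^c}$, we have
$\|(\rho^j)^{1/2}W_s\|_2=\|\rho^{1/2}W_s\|_2$. Hence (\ref{crude}) and
Theorem \ref{thm:rep}(a) give
\[
\|X_1W\|_{\rho,\sigma^j}^2\le C\|x\|_*^2\int_0^\infty
\|\rho^{1/2}W_s\|_2^2\,\frac{ds}{s}\le C\|x\|_*^2\,m_k .
\]
Finally, $X_2W=X_2(1-b)-X_2(1-a)$. By (\ref{scale}) and (\ref{comp}),
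\[
\|X_2W\|_{\rho,\sigma^j}\le\sqrt2\,\|X_2(\rho^{jk})^{-1/2}\|_2
+\|X_2(\rho^j)^{-1/2}\|_2 .
\]
This is at most $CN(x)$, because $\rho^j\le d^2\rho^{jk}$. \qed

\subsection{Proof of Theorem \ref{thm:two}}

Let $c_s=B_s(\sigma,\sigma^j)$, $c_s'=B_s(\sigma^k,\sigma^{jk})$ and
$v_s=c_s-c_s'$. Put
\[
Y_s=\rho(1-c_s)-sc_s\rho^j,\qquad Y_s'=\rho^k(1-c_s')-sc_s'\rho^{jk}.
\]
Since $c_s'\in\cA_{\{k\}^c}$,
\begin{equation}\label{YY}
Y_s'=E_kY_s+X_s,\qquad X_s=E_k(\rho v_s+sv_s\rho^j).
\end{equation}
Taking $\rho=\sigma$ in (\ref{YY}) shows that
$E_k(\sigma v_s+sv_s\sigma^j)=0$. Theorem \ref{thm:rep}(b) and (\ref{mono})
give
\begin{equation}\label{tri}
\sqrt{\delta_j(U+k)}\le\sqrt{\delta_j(U)}+\|X\|_{\rho^k,\rho^{jk}} .
\end{equation}

To estimate $X$, we use the Mellin integral
\[
\frac{u}{u+s}=\frac1{2i}\int_{\re z=1/2}\frac{(u/s)^z}{\sin\pi z}\,dz
\qquad(u>0).
\]
Substitute the relative modular operators $L_\sigma R_{\sigma^j}^{-1}$ and
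$L_{\sigma^k}R_{\sigma^{jk}}^{-1}$ for $u$, apply them to the identity
operator, and subtract. This yields
\[
v_s=\frac1{2i}\int_{\re z=1/2}\frac{s^{-z}f(z)}{\sin\pi z}\,dz .
\]
Because $f(0)=0$, the contour can be moved to $\re z=-3/4$. Moving it instead to
$\re z=3/2$ picks up the term $f(1)/s$. The sine grows like $e^{\pi|\im z|}$, so
Lemma \ref{lem:f} gives
\begin{equation}\label{vs}
N(v_s)\le C\beta\Theta\min(s^{3/4},s^{-1/2}),\qquad
N(sv_s-f(1))\le C\beta\Theta s^{-1/2}.
\end{equation}

For $s\le1$, Lemma \ref{lem:A} with $y=v_s$ and $x=sv_s$ gives
$M_s(X_s;\rho^k,\rho^{jk})\le C\beta^2\Theta^2s^{1/2}$.

For $s\ge1$, note that $f(1)=\sigma(\sigma^j)^{-1}-\sigma^k(\sigma^{jk})^{-1}$
satisfies $E_k(f(1)\sigma^j)=0$, and split
\[
X_s=E_k(f(1)\rho^j)+E_k\big(\rho v_s+(sv_s-f(1))\rho^j\big).
\]
Lemma \ref{lem:B} applies to the first term. Lemma \ref{lem:A} and (\ref{vs})
bound $M_s$ of the second by $C\beta^2\Theta^2/s$. Integrating against $ds/s$
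gives $\|X\|_{\rho^k,\rho^{jk}}\le C\beta\Theta$.

Since $\delta_j(U+k)\le m_j$, it follows from (\ref{tri}) that
\[
\delta_j(U+k)-\delta_j(U)\le C\beta\sqrt{m_j}\,\Theta .
\]
Now use $2\sqrt{m_jm_l}\le m_j+m_l$ and $\sum_le^{-\mu|j-l|}\le2$. \qed

\section{Block Factorization}

\subsection{Arbitrary weights}

We return to the original meaning of $\rho$ and $\sigma$.

\begin{theorem}\label{thm:main}
For every $(d,g,R)$ there are $\beta_0>0$ and $C<\infty$ with the following
property. If $\sigma$ is the Gibbs state of a spin system with these parameters
and $0\le\beta\le\beta_0$, then (\ref{main1}) and (\ref{main2}) hold for all
states $\rho$ and all non-negative weights $\alpha$.
\end{theorem}
\proof Take $\mu=\log2g$, and let $\theta_{jkl}$ be the coefficient of $m_l(U)$
in Theorem \ref{thm:two}. Then $\sum_{j,k}\theta_{jkl}\le C\beta$ for every $l$.
Erase the sites of a set $A$ one at a time. Since $m_l$ is decreasing,
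\begin{equation}\label{tele}
\delta_j(U\cup A)\le\delta_j(U)+\sum_{k\in A}\sum_l\theta_{jkl}\,m_l(U).
\end{equation}
Maximize over $A$, sum over $j$, and absorb the last term. This gives
\begin{equation}\label{close}
\sum_jm_j(U)\le(1+C\beta)\sum_j\delta_j(U).
\end{equation}

We now erase the sites in a random order, as in the definition of the Shapley
value. Let $t_l$, $l\in\Lambda$, be independent and uniform on $[0,1]$, and put
$U_t=\{l:t_l<t\}$. Given $t_j=t$, the set $U_{t_j}$ has the law of $U_t$
conditioned not to contain $j$. Hence every set function $F\ge0$ satisfies
\begin{equation}\label{order}
{\bf E}\,F(U_{t_j})\le\int_0^1\frac{{\bf E}\,F(U_t)}{1-t}\,dt,
\end{equation}
with equality if $F$ vanishes on sets containing $j$. Define
\[
\bar\delta_j={\bf E}\,\delta_j(U_{t_j}),\qquad
\bar m_j={\bf E}\,m_j(U_{t_j}).
\]
The increments telescope, so $\sum_j\bar\delta_j=D(\rho\|\sigma)$. From
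(\ref{close}) and (\ref{order}) we obtain
\begin{equation}\label{bars}
\sum_j\bar m_j\le(1+C\beta)D(\rho\|\sigma),\qquad
{\bf E}\,m_l(U_{t_j})\le\bar m_l\quad\hbox{for all }j,l.
\end{equation}

Let $S=A^c$. Telescoping from $A$ to $\Lambda$ gives
\begin{equation}\label{chain}
D(\rho_S\|\sigma_S)=D_\Lambda-D_A
=\sum_{j\in S}{\bf E}\,\delta_j(U_{t_j}\cup A).
\end{equation}
The right side is at most $\sum_{j\in S}\bar m_j$. Multiply by $\alpha_S$, sum
over $S$, and use (\ref{bars}). This proves (\ref{main2}).

For (\ref{main1}), insert (\ref{tele}) in (\ref{chain}) and use (\ref{bars}). We
find
\[
D_A\ge\sum_{k\in A}(\bar\delta_k-e_k),\qquad
e_k=\sum_{j,l}\theta_{jkl}\,\bar m_l,\qquad
\sum_ke_k\le C\beta D(\rho\|\sigma).
\]
Since $D_A$ increases with $A$, we may apply this to the part of $A$ on which
$\bar\delta_k>e_k$. Thus $D_A\ge\sum_{k\in A}(\bar\delta_k-e_k)_+$, and
\[
\sum_A\alpha_AD_A\ge\gamma(\alpha)\sum_k(\bar\delta_k-e_k)_+
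\ge(1-C\beta)\,\gamma(\alpha)\,D(\rho\|\sigma).\qed
\]

\subsection{Examples}

\noindent{\bf Example 1:} The order in $\beta$ cannot be improved. Take two
qubits with $H=-Z_1Z_2$, where $Z_l$ is a Pauli matrix, and let
$\rho=\sigma(1+\varepsilon(Z_1+Z_2))$. As $\varepsilon\to0$,
\[
\frac{D_1+D_2}{D(\rho\|\sigma)}\to1-\tanh\beta,\qquad
\frac{D(\rho_1\|\sigma_1)+D(\rho_2\|\sigma_2)}{D(\rho\|\sigma)}
\to1+\tanh\beta .
\]

\bigskip
\noindent{\bf Example 2:} For disjoint sets $S_1,\dots,S_m$, inequality
(\ref{main2}) reads
\[
\sum_{r=1}^mD(\rho_{S_r}\|\sigma_{S_r})\le(1+C\beta)D(\rho\|\sigma).
\]
This is the superadditivity studied in \cite{CLP1}, for any number of regions
and with no condition on their size or separation. The sets may be, for
instance, the even and odd sublattices of a box in ${\bf Z}^\nu$.

\bigskip
\noindent{\bf Example 3:} Let $\alpha$ be a probability distribution on blocks.
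The block heat-bath channel $\phi=\sum_A\alpha_A\phi_A$ is formed from the Petz
maps
\[
\phi_A(\rho)=\sigma^{1/2}(\sigma^A)^{-1/2}\rho^A(\sigma^A)^{-1/2}\sigma^{1/2}.
\]
Data processing gives $D(\phi_A(\rho)\|\sigma)\le D(\rho^A\|\sigma^A)$. By
convexity and (\ref{main1}),
\begin{equation}\label{contract}
D(\phi(\rho)\|\sigma)\le\big[1-(1-C\beta)\gamma(\alpha)\big]D(\rho\|\sigma).
\end{equation}
Since $D(\rho\|\sigma)\le|\Lambda|(\log d+2\beta)$, Pinsker's inequality shows
that $O(\gamma(\alpha)^{-1}\log(|\Lambda|/\varepsilon))$ steps bring any state
within trace distance $\varepsilon$ of $\sigma$. If each step updates the even
or the odd sublattice at random, $O(\log(|\Lambda|/\varepsilon))$ steps
suffice.

\bigskip
\noindent{\bf Example 4:} With $\alpha$ as in Example 3, the channel
$\sum_A\alpha_AE_A$ depolarizes a random set of sites, which may be arbitrarily
correlated. By joint convexity, it contracts the relative entropy of the pair
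$(\rho,\sigma)$ by the factor in (\ref{contract}).

\bigskip
Our proof needs $\beta$ to be small, and its constants depend on the local
dimension. In view of the single site results of \cite{GGW}, we expect the
restriction on the temperature to be unnecessary in one dimension.

\begin{conj}
For finite range quantum spin chains at any $\beta<\infty$, inequality
(\ref{main1}) holds with $1-C\beta$ replaced by a positive constant independent
of the length of the chain and of the weights.
\end{conj}

\end{document}
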